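# The exact decay threshold for radial symmetry of positive solutions of $(-\Delta)^s u=f(u)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For nonlinearities that are monotone near zero, we determine exactly which decay bounds force a positive solution in $\mathbb R^N$ to be radial. Decay to zero alone suffices if and only if $N\le 1+2s$. The results include $s=1$: the Gidas–Ni–Nirenberg conclusion can fail for decaying solutions in every dimension $N\ge4$. We also prove that every positive solution of $-\Delta u=u^p$ in $\mathbb R^3$, $p>5$, is radial, with no condition at infinity.

## 1. Introduction

Let $N\ge2$, $0<s\le1$ and $N>2s$, and let $f$ be locally Lipschitz on $[0,\infty)$. We study

$$(-\Delta)^su=f(u),\quad u>0\ \text{ in }\mathbb R^N,\qquad u(x)\to0\ \text{ as }|x|\to\infty. \tag{P}$$

Solutions are continuous distributional solutions. By standard regularity, they are $C^1$ and satisfy the equation pointwise.

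### Previous results

Felmer and Wang [FW], following [GNN, Li] for $s=1$, prove radial symmetry if $\frac{f(b)-f(a)}{b-a}\le C(a+b)^\gamma$ near zero and
$$u=O(|x|^{-\mu}),\qquad \mu>\max\{2s/\gamma,\ N/(\gamma+2)\}.$$
They point out that the decay hypothesis is the obstacle even for $f(u)=u^p$. The strongest other results I know are the following. The literature is cited from memory.

* No rate is needed if $f$ is nonincreasing near zero [LN, JW]. The direct method of moving planes [CLL] needs only $\mu\gamma>2s$.
* Subcritical and critical powers are classified without decay assumptions [GS, CGS, CLO, CLL].
* For $s=1$ and $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$, Zou [Z] proves symmetry for $f=u^p$ assuming $u=O(|x|^{-2/(p-1)})$. Guo [G] treats larger $p$ under finer asymptotic assumptions.
* Continuous Steiner symmetrization gives symmetry results under global integrability hypotheses [B, CHVY, DV].
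* The nonradial positive solutions I know of are singular [DGW] or do not tend to zero [M].

### New results

**Theorem 1 (symmetry).** *Suppose $f$ is monotone on some interval $[0,t_0]$, $t_0>0$, and $u$ solves (P). Assume either*
$$\int_1^\infty\frac{dr}{r^{N-2s}\,\big(\sup_{|x|\ge r}u\big)^2}=\infty \tag{A}$$
*or*
$$\liminf_{R\to\infty}\frac1R\int_{B_R}u\,|f(u)|=0. \tag{B}$$
*Then $u$ is radially symmetric and strictly decreasing about some point.*

**Theorem 2 (both conditions are sharp).** *Let $h:[0,\infty)\to(0,\infty)$ be any nonincreasing function with*
$$\int_1^\infty \frac{dr}{r^{N-2s}h(r)^2}<\infty .$$
*There are a nondecreasing $f\in C^1[0,\infty)\cap C^\infty(0,\infty)$ and a smooth solution of (P) that is not radial about any point, with $u(x)\le h(|x|)$ and $\int_{B_R}uf(u)=O(R)$.*

**Theorem 3 (Lane–Emden in $\mathbb R^3$).** *For $p>5$, every positive $C^2$ solution of $-\Delta u=u^p$ in $\mathbb R^3$ is radial about some point.*

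Together with [GS, CGS], Theorem 3 completes the classification of positive solutions in $\mathbb R^3$ for all $p>1$.

For $f$ monotone near zero, Theorems 1 and 2 have these consequences.

1. Decay to zero alone forces symmetry if and only if $N\le1+2s$.
2. If $N>1+2s$, the bound $u=O\big(|x|^{-(N-1-2s)/2}(\log|x|)^\vartheta\big)$ forces symmetry if and only if $\vartheta\le\frac12$.
3. Zou's theorem holds for every $s$, up to and including $p=\frac{N-1+2s}{N-1-2s}$.

Theorem 1 does not cover nonlinearities that oscillate near zero, and the nonlinearities in Theorem 2 are not pure powers.

**Method.** We decompose $f(u)$ into parallel segments, which attract each other. This is the sign property behind continuous Steiner symmetrization in [CHVY]. An asymmetric solution must transmit a nonzero force to infinity. We exclude this by an estimate in the spirit of the Nash-Williams recurrence criterion. The counterexample is an infinite chain of widening bumps under constant tension. It uses the reduction and balancing ideas familiar from multibump constructions such as [M].

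**Notation.** Put
$$\beta=N-2s,\qquad m=\tfrac12(\beta-1),\qquad G(x)=|x|^{-\beta},\qquad x=(x_1,x'),\qquad a\wedge b=\min(a,b).$$
Multiplying $f$ by a constant, we replace $(-\Delta)^s$ by its multiple $\mathcal L$ with fundamental solution $G$.

## 2. A Liouville theorem for chords

In this section $u\in C^1(\mathbb R^N)$ is positive, $g$ is locally Lipschitz and nondecreasing with $g(0)=0$, and
$$u=v+G*g(u),\qquad v\ge0\text{ continuous}.$$
We assume one of the following:

* **(A′)** $u\to0$ at infinity and (A) holds.
* **(B′)** $\liminf_{R\to\infty} R^{-1}\int_{B_R}u\,g(u)=0$.

A *chord* $I$ of level $t_I=t>0$ is a component of the intersection of $\{u>t\}$ with a line $\mathbb R\times\{x'\}$. Define a measure $\nu$ on chords by summing over components and then integrating against $dg(t)\,dx'$. Components can be enumerated measurably by the rationals they contain. The layer-cake formula gives
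$$\int\Big(\int_I\varphi\Big)d\nu=\int\varphi\,g(u)\,dx,\qquad \int t_I\,|I\cap B_R|\,d\nu\le\int_{B_R}u\,g(u). \tag{1}$$

Almost every chord is bounded. This is clear under (A′), and follows from (1) and Fatou's lemma under (B′). Let $a_I,b_I\in\mathbb R^N$ be its left and right endpoints, $r_I$ its half-length, and $c_I$ the first coordinate of its midpoint. Then $u(a_I)=u(b_I)=t_I$. Put $\phi(I)=v(b_I)-v(a_I)$.

**Proposition 4.** *Suppose $\phi\in L^1(\nu)$ and $\int\phi\,d\nu=0$. Suppose also that $\phi\le0$ on $\{c>\lambda\}$ and $\phi\ge0$ on $\{c<\lambda-L\}$ for some $L>0$. Then one of the sets $\{c>\lambda\}$ and $\{c\le\lambda\}$ is $\nu$-null.*

**Proof.** The hypotheses are translation invariant, so take $\lambda=0$. Suppose that $\mathcal I_+=\{c>0\}$ and $\mathcal I_-=\{c\le0\}$ both have positive measure. Write
$$z_I=|c_I|,\qquad n_I=\min(|a_I|,|b_I|),\qquad \ell_I=\max(|a_I|,|b_I|).$$
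Elementary geometry gives
$$r,z\le\ell,\qquad |r-z|\le n,\qquad \ell-n\le2(r\wedge z).$$
By the one-dimensional area formula, $\nu\{n\le R\}\le C_R\int_{B_R}|\partial_1u|<\infty$.

If $\rho\ge n_I$, then $|I\cap B_{2\rho}|\ge r_I\wedge\rho$. Since $G*g(u)\le u$, it follows that
$$\rho^{-\beta}\int_{n\le\rho}(r\wedge\rho)\,d\nu+\int_{n>\rho}n^{-\beta}(r\wedge n)\,d\nu\le C\inf_{B_\rho}u. \tag{2}$$

**Step 1: the force between two chords.** Let $\xi$ be the distance between the lines containing $I$ and $J$. It is positive for almost every pair. Put $\Delta=c_J-c_I$ and $k(\tau)=(\tau^2+\xi^2)^{-\beta/2}$, and define
$$\Gamma(I,J)=\int_J[G(b_I-y)-G(a_I-y)]\,dy=\int_{|r_I-r_J|}^{r_I+r_J}[k(\tau-\Delta)-k(\tau+\Delta)]\,d\tau .$$
The second equality uses that the integrand is odd in $\tau$.

Thus $\Gamma=\kappa(I,J)(c_J-c_I)$, where $\kappa$ is symmetric and is positive if $\Delta\ne0$. Set $\kappa=0$ if $\Delta=0$. Since $1-y^{\beta/2}\asymp1-y$ on $[0,1]$,
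$$|\Gamma|\asymp\int_{|r_I-r_J|}^{r_I+r_J}\frac{\tau|\Delta|}{(\tau+|\Delta|)^2+\xi^2}\;k(\tau-|\Delta|)\,d\tau. \tag{3}$$

Define the symmetric quantities
$$E=\int_{|r_I-r_J|}^{r_I+r_J}k(\tau-|\Delta|)\,d\tau,\qquad \delta=\max(|a_I-a_J|,|b_I-b_J|).$$
We have $E\le\int_J[G(a_I-y)+G(b_I-y)]\,dy$, and the denominator in (3) is at least $\delta^2$. Hence
$$|\Gamma|\le E,\qquad \kappa\delta^2\le C\max(r_I,r_J)E,\qquad \int E(I,J)\,d\nu(J)\le2t_I. \tag{4}$$

For distant chords we have
$$|\Gamma|\le Cn_J^{-\beta-2}\,r_I\,(r_J\wedge n_J)(|\Delta|\wedge n_J)\qquad\text{if }\ell_I\le n_J/2. \tag{5}$$
Indeed, $k(\tau-|\Delta|)$ is the value of $G$ at the difference of a point of $\bar I$ and an endpoint of $J$, so it is at most $Cn_J^{-\beta}$. The denominator in (3) is at least $\max(\tau^2,\Delta^2,n_J^2/4)$. The range of integration has length $2(r_I\wedge r_J)$, and $\tau\le2\max(r_I,r_J)$.

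For chords on opposite sides, summing over powers of two,
$$\sum_{\rho\ge\max(n_I,n_J)}\rho^{-\beta-2}(r_I\wedge\rho)(r_J\wedge\rho)(|\Delta|\wedge\rho)\le C|\Gamma|. \tag{6}$$
To prove this, assume $r_I\le r_J$ and put $n=\max(n_I,n_J)$. Then $\xi\le2n$ and $|r_I+r_J-|\Delta||\le2n$. Restricting (3) to $\tau=r_I+r_J-y$ with $0<y<r_I$ gives
$$|\Gamma|\ge c\,\frac{r_J|\Delta|}{(r_J+n)^2}\int_0^{r_I}(n+y)^{-\beta}dy .$$
The integral is at least $c\sum_{\rho\ge n}\rho^{-\beta}(r_I\wedge\rho)$. The fraction is at least $c\rho^{-2}(r_J\wedge\rho)(|\Delta|\wedge\rho)$ for every $\rho\ge n$. The latter is immediate if $r_J\le4n$, and otherwise follows from $|\Delta|\ge r_J/2$. This proves (6).

**Step 2: the localized equation.** The identity $u(a_I)=u(b_I)$ reads $\phi(I)+\int\Gamma(I,J)\,d\nu(J)=0$. For $I\in\mathcal I_\pm$ this becomes
$$\mathcal F(I)+\int_{\mathcal I_\pm}\kappa\,(z_I-z_J)\,d\nu(J)=\pm\phi(I),\qquad \mathcal F(I):=\int_{\mathcal I_\mp}|\Gamma(I,J)|\,d\nu(J)>0 .$$

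Fix a side. Until Step 5, all integrals are over that side. For $R\ge1$ define
$$\Omega_R=\{\ell\le32R\},\qquad \mathcal J_R=\{n\le16R,\ \ell>32R\},$$
$$\Theta_R=\int_{n>16R}n^{-\beta-2}(r\wedge n)(z\wedge n)\,d\nu .$$
By (2), $\Theta_R\le CR^{-1}\inf_{B_{16R}}u$.

Multiply the equation by a bounded $\psi\ge0$ supported in $\{\ell\le8R\}$ and integrate. The integrals converge absolutely by (4). Symmetrize the part with $J\in\Omega_R$. In the remaining part only pairs with $z_J>z_I$ have the unfavourable sign, and for them $|\Delta|\le z_J$. Use (4) if $J\in\mathcal J_R$, and (5) otherwise. We obtain
$$\begin{aligned}\int\psi\mathcal F+\frac12\iint_{\Omega_R^2}&\kappa\,(z_I-z_J)(\psi_I-\psi_J)\\ &\le\pm\int\phi\psi+2\|\psi\|_\infty\int_{\mathcal J_R}t+C\Theta_R\int\psi r.\end{aligned} \tag{7}$$

Let $\eta=\eta^R$ be the function of $\ell$ that equals $1$ for $\ell\le4R$, equals $0$ for $\ell\ge8R$, and is linear in between. Then $|\eta_I-\eta_J|\le\delta/R$.

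**Step 3: conclusion under (B′).** Take $\psi=\eta$ on $\mathcal I_+$. We have $\kappa|z_I-z_J||\eta_I-\eta_J|\le\kappa\delta^2/R$. Apply (4), integrating first over the shorter chord. The double integral in (7) is then at most $CR^{-1}\int_{\Omega_R}t\,r$ in absolute value.

Every chord in $\mathcal J_R$ has length at least $16R$ inside $B_{32R}$. So (1), (7) and the bound on $\Theta_R$ give
$$\int\eta^R\mathcal F\le \frac CR\int_{B_{32R}}u\,g(u).$$
Under (B′) this contradicts $\mathcal F>0$.

**Step 4: a flux estimate under (A′).** From now on $R$ and $\rho$ are powers of two. Put $h=h(R)=\sup_{|x|\ge R}u$ and $\omega=R^mh$. Note that $t_I\le h$ whenever $\ell_I\ge R$. Define
$$M(\rho)=\int_{n\le\rho}(r\wedge\rho),\qquad D(\rho)=\int_{n\le\rho}(r\wedge\rho)(z\wedge\rho),\qquad \Phi(R)=\int_{n\le R}\mathcal F,$$
$$M^*=M(256R),\qquad D^*=D(256R),\qquad Q=R\sum_{\rho\ge R}\rho^{-\beta-3}D(\rho).$$
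From (2) and $D(\rho)\le\rho M(\rho)$, with Cauchy–Schwarz for the last bound,
$$M^*\le CR^\beta h,\quad Q\le \frac{Ch}R,\quad D^*\le C\min(RM^*,R^{\beta+2}Q),\quad \Theta_R^2\le \frac{ChQ}R. \tag{8}$$
On $\mathcal J_R$ we have $r\wedge z\ge R$, so $\int_{\mathcal J_R}t\le hR^{-2}D(16R)$.

We claim that for every weight $0\le w\le1$,
$$\iint_{\Omega_R^2}\kappa\,w_Iw_J(\eta_I-\eta_J)^2\le \frac{Ch}{R^2}\int_{\Omega_R}w\,r. \tag{9}$$
By symmetry, consider pairs with $r_J\le r_I$ and $\eta_I\ne\eta_J$. The integrand is at most $CR^{-2}w_Ir_IE$.

* If $\ell_I\ge R$, then $\int E\,d\nu(J)\le2h$.
* If $\ell_I<R$, then $\ell_J>4R$ and $r_J<R$, so $J$ lies outside $B_{2R}$. Then $E\le4r_JR^{-\beta}$, whose integral over $\Omega_R$ is at most $Ch$ by (2).

This proves (9).

Apply (7) at scale $8R$ with $\psi=\tilde\eta^2z$, where $\tilde\eta=\eta^{8R}$. Here $\pm\int\phi\psi\le L\|\phi\|_1$. Use the identity
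$$(z_I-z_J)(\psi_I-\psi_J)=(\tilde\eta_Iz_I-\tilde\eta_Jz_J)^2-z_Iz_J(\tilde\eta_I-\tilde\eta_J)^2$$
and (9) at scale $8R$ with $w=z/(256R)$. Since $\tilde\eta=1$ on $\Omega_R$, we get
$$\iint_{\Omega_R^2}\kappa\,(z_I-z_J)^2\le C\Big(1+\frac{hD^*}R\Big). \tag{10}$$

Now take $\psi=\eta^R$ in (7). On either side, $\pm\int\phi\eta^R\to\int_{\mathcal I_+}\phi\le0$, because $\phi$ has total integral zero. Chords with $n\le R$ and $\eta<1$ have $r\wedge z\ge R$, so they contribute at most $2hR^{-2}D^*$ to $\Phi(R)$. Cauchy–Schwarz, (9) and (10) give
$$\Phi(R)\le o(1)+\frac{ChD^*}{R^2}+C\Theta_RM^*+C\Big(\frac{hM^*}{R^2}\Big)^{1/2}\Big(1+\frac{hD^*}R\Big)^{1/2}.$$
Using (8), and now displaying the side,
$$\Phi_\pm(R)\le o(1)+C\omega R^{-1/2}+C\omega\sqrt{M_\pm^*Q_\pm}. \tag{11}$$

**Step 5: summation over scales.** For $R=2^k$, $k\ge0$, write $\omega_k=\omega$ and set
$$e_k^\pm=M_\pm^*Q_\mp,\qquad S_k^\pm=1+\sum_{j\le k}e_j^\pm .$$
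By (8), $e_k^\pm\le C\omega_k^2$.

Write $e_j^\pm$ as an integral over $\mathcal I_\pm\times\mathcal I_\mp$, and use $z_J\le|\Delta|$ and $\sum_{2^j\le\rho}2^j/\rho\le2$. Then (6), with $256\rho$ in place of $\rho$, gives $\sum_{j\le k-8}e_j^\pm\le C\Phi_\pm(2^k)$. Since $\Phi_\pm$ is nondecreasing and eventually positive,
$$S_{k-8}^\pm\le C\Phi_\pm(2^k)\qquad\text{for large }k.$$

Suppose $k$ is large and $\omega_k\le2^{k/4}$. The first two terms on the right of (11) can then be absorbed. Multiplying the inequalities for the two sides gives $\Phi_+\Phi_-\le C\omega_k^2(e_k^+e_k^-)^{1/2}$. Hence, for at least one sign, $S_{k-8}^2\le C\omega_k^2e_k$. For that sign, using also $e_k\le C\omega_k^2$,
$$\omega_k^{-2}\le\frac{Ce_k}{(S_{k-8}+e_k)^2}\le C\Big(\frac1{S_{k-8}}-\frac1{S_k}\Big).$$
The right side is summable for each sign. The remaining large $k$ satisfy $\omega_k^{-2}<2^{-k/2}$. Therefore
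$$\sum_k2^{k(1-\beta)}h(2^k)^{-2}=\sum_k\omega_k^{-2}<\infty .$$
Since $h$ is monotone, this contradicts (A). ∎

## 3. Proof of Theorem 1

We may assume $t_0<\max u$. Testing the equation against translates of a fixed test function shows $f(0)=0$.

Put $x^\mu=(2\mu-x_1,x')$ and $H_\mu=\{x_1>\mu\}$. For $w\in C^1$ let
$$q_w(x,\mu)=\frac{w(x^\mu)-w(x)}{x_1-\mu}\qquad(x_1\ge\mu),$$
extended continuously by $-2\partial_1w$ on $x_1=\mu$. We use two standard facts.

**(M)** *If $w$ is odd about $\partial H_\mu$, vanishes at infinity, and satisfies $\mathcal Lw\ge0$ classically on $H_\mu\cap\{w<0\}$, then $w\ge0$ in $H_\mu$.*

For $s=1$ this is the weak maximum principle. For $s<1$, pairing $y$ with $y^\mu$ shows that $\mathcal Lw<0$ at a negative minimum in $H_\mu$.

**(S)** *If $q_u(\cdot,\mu)\ge0$ and is not identically zero, then it is positive on $\overline{H_\mu}$.*

To see this, let $G_a$ be the kernel of $(\mathcal L+a)^{-1}$. It is a positive mixture of Gaussians, and $u=G_a*\tilde f(u)$ with $\tilde f(t)=f(t)+at$. For large $a$, $\tilde f$ is strictly increasing on the range of $u$. Now
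$$u(x^\mu)-u(x)=\int_{H_\mu}[G_a(x-y)-G_a(x-y^\mu)]\,[\tilde f(u(y^\mu))-\tilde f(u(y))]\,dy .$$
This gives (S), using Fatou's lemma on the boundary.

Call $\lambda$ *admissible* if $q_u(\cdot,\mu)\ge0$ for all $\mu\ge\lambda$.

**Step 1: a criterion for admissibility.** For a level $\varepsilon'>0$, consider the condition
$$q_u(x,\mu)>0\quad\text{whenever }x_1\ge\mu\ge\lambda\text{ and }u(x)\ge\varepsilon'. \tag{12}$$
It is vacuous for large $\lambda$. If $f$ is nonincreasing on $[0,t_0]$, then (12) with $\varepsilon'=t_0$ implies admissibility, by (M).

Suppose instead that $f$ is nondecreasing on $[0,t_0]$. Then $f(u)\ge0$ outside the compact set $\mathcal C=\{u\ge t_0\}$. As $a\downarrow0$ we have $G_a\uparrow G$ and $aG_a*u\to0$. Hence $u=G*f(u)$, with absolute convergence.

For $0<\varepsilon<t_0$ set
$$g(t)=f(t\wedge\varepsilon),\qquad \sigma=f(\max(u,\varepsilon))-f(\varepsilon),\qquad v=G*\sigma .$$
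Then $\sigma$ is Lipschitz with compact support, $u=v+G*g(u)$, and $v\le u$.

As $\varepsilon\to0$, $v\to u$ in $C^1_{\rm loc}$. Indeed, on any fixed ball $g(u)$ is eventually the constant $f(\varepsilon)$, and dominated convergence handles the exterior. Take $\varepsilon$ so small that $v\ge t_0/2$ on $\mathcal C$, and choose $\varepsilon'\in(0,\varepsilon)$ with $f(\varepsilon')\le f(\varepsilon)/2$. Consider also the condition
$$q_v(x,\mu)\ge0\quad\text{whenever }x_1\ge\mu\ge\lambda\text{ and }x^\mu\in\mathcal C. \tag{13}$$
Since $v\le u\to0$, it holds for $\lambda\ge L_0$, with $L_0$ independent of $\varepsilon$.

*We claim that (12) and (13) imply that $\lambda$ is admissible.*

Let $\mu\ge\lambda$, and suppose $v(x^\mu)<v(x)$ at some $x\in H_\mu$. By (12) and (13),
$$\max(u(x),\varepsilon)\le\max(u(x^\mu),\varepsilon)\le t_0,$$
so $\sigma(x^\mu)\ge\sigma(x)$. Thus (M) gives $q_v(\cdot,\mu)\ge0$ for all $\mu\ge\lambda$.

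It follows that $\phi\le0$ on $\{c>\lambda\}$. Letting $\mu\to\infty$ shows $v\ge0$. The same argument for distant planes in the opposite direction gives $\phi\ge0$ on $\{c<\lambda-L\}$ for some $L$.

By (1), $\int|\phi|\,d\nu\le\int|\partial_1\sigma|\,G*g(u)<\infty$, and
$$\int\phi\,d\nu=\int g(u)\,\partial_1v=\int(u-v)\,\partial_1\sigma=0 .$$
Here $\int u\,\partial_1\sigma=0$ because $\sigma$ is a compactly supported function of $u$, and $\int v\,\partial_1\sigma=0$ because $G$ is even. So Proposition 4 applies.

By (12), all chords of level at least $\varepsilon'$ have $c<\lambda$. They have positive measure unless $f(\varepsilon)=0$, in which case $\nu=0$. In either case $c\le\lambda$ almost everywhere. By (1), $G*g(u)$ then satisfies the reflection inequality for every $\mu\ge\lambda$. Adding $v$ proves the claim.

**Step 2: moving the plane.** Large $\lambda$ are admissible. The least admissible value $\lambda_0$ is finite, because $u>0$ vanishes at infinity. We have $\partial_1u\le0$ in $H_{\lambda_0}$.

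Suppose $q_u(\cdot,\lambda_0)\not\equiv0$. By (S), $\partial_1u<0$ on $\partial H_{\lambda_0}$. This excludes symmetry about any plane $\mu>\lambda_0$. So, by (S) again, $q_u>0$ for all $\mu\ge\lambda_0$.

In the nondecreasing case, compactness for $\mu\le L_0$ and the $C^1_{\rm loc}$ convergence give (13) for some small $\varepsilon$ and some $\lambda<\lambda_0$. In both cases, once $\varepsilon'$ is fixed, compactness gives (12) for $\lambda<\lambda_0$ close to $\lambda_0$. This contradicts the minimality of $\lambda_0$.

Thus $u$ is symmetric about $\partial H_{\lambda_0}$. A second, parallel plane of symmetry would make $u$ periodic, so (S) gives $\partial_1u<0$ in $H_{\lambda_0}$.

The same holds in every direction. The symmetry planes for the coordinate directions meet at the unique maximum point of $u$, and every other symmetry plane must contain that point. Hence $u$ is radial and strictly decreasing. ∎

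## 4. Proof of Theorem 3

The Riesz representation of positive superharmonic functions gives $u=c+G*g(u)$, with $g(t)=t^p/4\pi$ and a constant $c\ge0$. Finiteness of the potential forces $c=0$. We verify (B′) using the technique of Sobolev inequalities on spheres due to Serrin–Zou and Souplet [So].

Testing the equation with a high power of a cutoff gives $\int_{B_2}u^p\le C(p)$. Put $\mathcal E(r)=\int_{B_r}u^{p+1}$. Pohozaev's identity is
$$\Big(\frac12-\frac3{p+1}\Big)\mathcal E(r)=\int_{\partial B_r}\Big(\frac r2|\nabla u|^2-ru_r^2-\frac12uu_r-\frac{r\,u^{p+1}}{p+1}\Big).$$
Since $p>5$ and $W^{1,1}(S^2)\subset L^2(S^2)$, for $1\le r\le2$ we get
$$\mathcal E(r)^{1/2}\le C\int_{\partial B_r}\big(u+|\nabla u|+|D^2u|\big).$$

Let $1\le r<r'\le2$ and $q=1+\frac1{4p}$. Average over radii in $(r,\frac{r+r'}2)$ and use the interior $W^{2,q}$ estimate:
$$\mathcal E(r)^{1/2}\le C(r'-r)^{-3}\big(\|u^p\|_{L^q(B_{r'})}+\|u\|_{L^q(B_{r'})}\big).$$
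By Hölder's inequality, $\int_{B_{r'}}u^{pq}\le C\mathcal E(r')^{1/4}$. Thus
$$1+\mathcal E(r)\le C(r'-r)^{-6}(1+\mathcal E(r'))^{1/2}.$$
Iterating along $r_k=2-2^{-k}$, and using $\mathcal E(2)<\infty$, gives $\mathcal E(1)\le C(p)$. Applying this to $R^{2/(p-1)}u(Rx)$ yields
$$\int_{B_R}u^{p+1}\le CR^{1-4/(p-1)}=o(R).$$

Proposition 4 now applies with $v=0$ and every $\lambda$. So $c_I$ equals a constant $\lambda_0$ almost everywhere. By (1), $u$ is a superposition of potentials of segments centred on $\{x_1=\lambda_0\}$. It is therefore symmetric about this plane and strictly decreasing away from it. This holds in every direction, and we conclude as in Section 3. ∎

## 5. Proof of Theorem 2

The hypothesis forces $\beta>1$, so $m>0$. Put
$$p=1+\frac{2s}m,\qquad \alpha=\beta p-N>0 .$$
Note that $mp=m+2s$ and $m(p+1)=N-1$. It suffices to obtain $u\le Ch(|x|)$, since we can then rescale $u$ and $f$.

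### 5.1. A nondegenerate bump

**Lemma 5.** *There are a radial $\rho_0\in C_c^\infty$ with $\rho_0\ge0$, and a smooth nondecreasing $f_0$, with the following properties. The function $V=G*\rho_0$ is strictly radially decreasing and $\rho_0=f_0(V)$. The function $f_0$ vanishes below $V(2)$ and is constant above $V(1)$. With $W=f_0'(V)$, the continuous solutions of $\varphi=G*(W\varphi)$ are spanned by $\partial_1V,\dots,\partial_NV$.*

**Proof.** Consider smooth radial $W\ge0$ with $\{W>0\}=\{1<|x|<2\}$. The operator $\mathcal A\varphi=G*(W\varphi)$ is compact and self-adjoint on $L^2(W\,dx)$. Its eigenfunctions with nonzero eigenvalue are smooth.

On spherical harmonics of degree $j$, it acts through a radial kernel $k_j(r,r')$, and
$$k_0>k_1>k_2>\dots>0 .$$
Indeed, as in [FLS], $G$ is a positive mixture of Gaussians $e^{-t|x|^2}$. For a Gaussian, $k_j$ is a positive factor independent of $j$ times the modified Bessel function $I_{j+N/2-1}(2trr')$, which is positive and strictly decreasing in $j$.

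By Perron–Frobenius, the top eigenvalue $\mu(W)$ of $k_1$ is simple, with a positive normalized eigenfunction $\psi$. All eigenvalues for $j\ge2$ are smaller.

Choose $W$ to minimize the multiplicity of $\mu(W)$ as an eigenvalue of $k_0$. Suppose this multiplicity is positive. For smooth radial $b$, the weight $e^{2tb}W$ gives an operator unitarily equivalent to $e^{tb}\mathcal Ae^{tb}$. By minimality, all radial eigenvalue branches issuing from $\mu(W)$ equal $\mu(e^{2tb}W)$ for small $t$.

First-order perturbation theory then gives $\langle b\varphi,\varphi\rangle=\langle b\psi,\psi\rangle$ in $L^2(Wr^{N-1}dr)$, for each normalized radial eigenfunction $\varphi$ with eigenvalue $\mu(W)$. As $b$ is arbitrary, $|\varphi|=\psi$ on $(1,2)$. So $\varphi=\pm\psi$, contradicting $k_0>k_1$. The multiplicity is therefore zero.

Scale $W$ so that $\mu(W)=1$, and extend $\psi$ to $(0,\infty)$ by its equation. Put $\rho_0(r)=\int_r^\infty W\psi$. Then $V'=-\psi<0$ and $\rho_0'=WV'$. The relation $f_0(V)=\rho_0$ defines the required $f_0$. ∎

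We have $V\asymp(1+|x|)^{-\beta}$. Fix $R_0>2$ with $6V(R_0)<V(2)$. Let $B=\overline{B_{R_0}}$, and let $X$ be the space of continuous functions on $B$ depending only on $(x_1,|x'|)$.

On $X$, the operator $1-\mathcal A$ is Fredholm of index zero, with kernel spanned by $\partial_1V$. Its range is $L^2$-orthogonal to
$$Y:=\partial_1\rho_0=W\partial_1V .$$
Hence there is a bounded linear map $X\to X\times\mathbb R$, $e\mapsto(\varphi,c)$, solving
$$\varphi-\mathcal A\varphi=e+cY. \tag{14}$$

### 5.2. Sizes and positions

Replace $h$ by $\min(h,(1+r)^{-m/2})$, which preserves the hypothesis. Define
$$d(r)=\sup_{\tau\ge1}\tau^{-3/2}h(\tau r)^{-1/m}\quad(r\ge1),\qquad d(r)=d(1)\quad(r\le1).$$
Then $d\ge1$ is nondecreasing and tends to infinity, $d^{-m}\le h$, and $r^{-3/2}d(r)$ is nonincreasing. For $r\ge1$ we have $d(r)^{2m}\le C\sum_{j\ge1}2^{-3mj}h(2^jr)^{-2}$, so
$$\int_1^\infty\Big(\frac{d(r)}r\Big)^{2m}\frac{dr}r<\infty. \tag{15}$$
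In particular, $d(r)\le C(1+r)$.

We choose four parameters in this order: $\theta$ small, $\Lambda$ large, $K$ large, $\varepsilon$ small. Constants $C$ are independent of all four. Constants $C_\Lambda$ may depend on $\Lambda$, and $C_*$ on $\Lambda$ and $K$.

Set $\bar z_0=0$. For $i\ge0$, let $d_i$ be the largest integer power of $\Lambda$ not exceeding $d(\bar z_i)$, and put $\bar z_{i+1}=\bar z_i+d_i$. Extend by $\bar z_{-i}=-\bar z_i$ and $d_{-i}=d_i$, and write $\bar\gamma_i=\bar z_{i+1}-\bar z_i$.

We allow all configurations $(z_i)_{i\in\mathbb Z}$ with
$$z_0=0,\qquad \gamma_i:=z_{i+1}-z_i\in[\bar\gamma_i,K\bar\gamma_i],$$
and identify $z_i$ with the point $z_ie_1$. All estimates below are uniform in $i$ and in the configuration.

For $q>0$ define
$$S_q(x)=\sum_i\frac{d_i^{q+1}}{(d_i+|x-z_i|)^{2q+1}},\qquad H(x)=\frac{d(|x|)}{(d(|x|)+|x'|)^2}.$$

**Lemma 6.** *For fixed $q>0$, $C_*^{-1}H^q\le S_q\le C_*H^q$. Moreover,*
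$$G*S_m^p\le C_*S_m,\qquad \sup_{x_1}\int_{\mathbb R^{N-1}}H^{N-1}dx'<\infty. \tag{16}$$

**Proof.** For $t\in[z_i,z_{i+1}]$, the numbers $d(|t|)$, $d_i$ and $\gamma_i$ are comparable. So $S_q(x)$ is comparable to
$$\int_{\mathbb R}d(|t|)^q\,\big(d(|t|)+|x-te_1|\big)^{-2q-1}dt .$$
Let $R=1+|x|$. The regions $|t|\le|x|/2$ and $|t|\ge2R$ contribute at most $Cd(|x|)^qR^{-2q}\le CH^q$. In the second region we use the monotonicity of $r^{-3/2}d(r)$. In the remaining region $d(|t|)\asymp d(|x|)$, and direct integration gives at most $CH^q$.

For the lower bound, integrate over $t$ of the same sign as $x_1$ with $|x|\le|t|\le|x|+d(|x|)+|x'|$.

It follows that $S_m^p\le C_*S_{m+2s}$. Also $G*S_{m+2s}\le CS_m$ term by term, by scaling the estimate $G*(1+|x|)^{-N-2s}\le C(1+|x|)^{-\beta}$.

In the last integral, the region $|x'|\le1+|x_1|$ contributes at most $C$, because $d(|x|)\asymp d(|x_1|)$ there. The rest contributes at most $C\int_1^\infty(d(r)/r)^{N-1}dr/r$, which is finite by (15). ∎

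### 5.3. The nonlinearity

Define
$$f(t)=\varepsilon^{-N}\sum_{k\ge0}\Lambda^{-kmp}f_0(\varepsilon^\beta\Lambda^{km}t),\qquad F(t)=\int_0^tf .$$
Locally in $(0,\infty)$, only finitely many terms are nonconstant. Summing geometric series gives
$$0\le f(t)\le C\varepsilon^\alpha t^p,\qquad 0\le f'(t)\le C\varepsilon^\alpha t^{p-1}. \tag{17}$$
So $f$ has the stated regularity and monotonicity.

Write
$$[\varphi]_i(x)=\varphi\Big(\frac{x-z_i}{\varepsilon d_i}\Big),\qquad A_i=\varepsilon^{-\beta}d_i^{-m},\qquad P_i=\varepsilon^{-N}d_i^{-mp}.$$
Then $G*(P_i[\varphi]_i)=A_i[G*\varphi]_i$. Set
$$V_i=A_i[V]_i\asymp \frac{d_i^{m+1}}{(\varepsilon d_i+|x-z_i|)^{\beta}},\qquad U=\sum_iV_i .$$
Thus $C^{-1}S_m\le U\le C\varepsilon^{-\beta}S_m$.

The *cores* are the balls $B^i=z_i+\varepsilon d_iB$. For small $\varepsilon$, their radii are less than one eighth of the adjacent gaps. If $z_i$ is a centre nearest to $x$, then $U-V_i\le C_*S_m$ at $x$. In particular,
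$$U-V_i\le C_*\varepsilon^\beta A_i\le\theta^2A_i\quad\text{on }B^i. \tag{18}$$

From now on, $u$ is any continuous function of $(x_1,|x'|)$ with $|u-U|\le\theta U$. On $B^i$ write $u=A_i[V+\varphi_i]_i$, so that $\|\varphi_i\|_X\le C\theta$. Decompose
$$f(u)=\sum_iP_i\,[1_Bf_0(V+\varphi_i)]_i+\mathcal R,\qquad \mathcal R\ge0 .$$
We claim that, for $\Lambda$ large and then $\varepsilon$ small,
$$G*\mathcal R\le\theta^2U,\qquad \mathcal R\le\theta P_i\ \text{ on }B^i. \tag{19}$$

Let $z_i$ be nearest to $x$. If $V_i\le U-V_i$ at $x$, then (17) gives $\mathcal R\le C_*\varepsilon^\alpha S_m^p$ there.

Otherwise $u\le3V_i$; this case includes the core. The terms of $f(u)$ with $\Lambda^k<d_i$ vanish once $3\Lambda^{-m}V(0)<V(2)$. The term with $\Lambda^k=d_i$ vanishes outside the core, by the choice of $R_0$. Fix $p_1\in(N/\beta,p)$. Summing the remaining terms gives
$$\mathcal R\le CP_i\,(\Lambda^{-m}\wedge[V]_i)^p\le C\Lambda^{-m(p-p_1)}P_i[V^{p_1}]_i .$$
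Since $G*V^{p_1}\le CV$, (16) yields
$$G*\mathcal R\le\big(C\Lambda^{-m(p-p_1)}+C_*\varepsilon^\alpha\big)U .$$
This proves (19). In particular, $G*f(u)\le CU$.

### 5.4. The tension across a gap

Let $\chi$ be smooth and nondecreasing, equal to $0$ below $-\frac18$ and to $1$ above $\frac18$. Let $\zeta_i=(z_i+z_{i+1})/2$ and $\chi_i(x)=\chi((x_1-\zeta_i)/\gamma_i)$. With $\rho=f(u)$, define
$$T[\eta]=\frac\beta2\iint\rho(x)\rho(y)\frac{(\eta(x)-\eta(y))(x_1-y_1)}{|x-y|^{\beta+2}}\,dx\,dy-\int F(u)\,\partial_1\eta ,$$
and put $T_i=T[\chi_i]$.

**Lemma 7.** *These integrals converge absolutely for $\eta=\chi_i$. There are $T_*>0$ and $K$, depending on $\Lambda$, such that for all sufficiently small $\varepsilon$,*
$$T_i>T_*\ \text{ if }\gamma_i=\bar\gamma_i,\qquad T_i<T_*\ \text{ if }\gamma_i=K\bar\gamma_i .$$

**Proof.** Let $R$ range over $2^k\gamma_i$, $k\ge0$, and set $b_R=(d(|\bar z_i|+R)/R)^m$. Since $d(|\bar z_i|+R)\le C_\Lambda\bar\gamma_i+Cd(R)$,
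$$\sum_Rb_R^2\le C_\Lambda\Big[\Big(\frac{\bar\gamma_i}{\gamma_i}\Big)^{2m}+\int_{\gamma_i}^\infty\Big(\frac{d(r)}r\Big)^{2m}\frac{dr}r\Big]\le C_\Lambda. \tag{20}$$

Put $\langle x\rangle=\gamma_i+|x-\zeta_ie_1|$ and $Z=\{|x_1-\zeta_i|\le\langle x\rangle/4\}$. On $Z$ we have $|x_1-\zeta_i|\le(\gamma_i+|x'|)/3$, whereas $|z_j-\zeta_i|\ge\gamma_i/2$ for all $j$. So if $x\in Z$ and $\langle x\rangle\asymp R$, then
$$|x-z_j|\ge c\,(R+|\bar z_j-\bar z_i|)\quad\text{for all }j.$$
Apply Lemma 6 to the reference configuration $(\bar z_j)$ at the point $\bar z_ie_1+Re_2$. For such $x$ this gives
$$U(x)\le C_\Lambda R^{-m}b_R ,$$
with a constant independent of $K$. Evaluating $G*\rho\le CU$ at $\zeta_ie_1+Re_2$ then gives
$$\int_{\langle x\rangle\le2R}\rho\le C_\Lambda R^{m+1}b_R .$$

In the double integral, consider pairs with $R\le\max(\langle x\rangle,\langle y\rangle)<2R$.

* Pairs with $|x-y|\ge R/16$ contribute at most $C_\Lambda R^{-\beta-1}(R^{m+1}b_R)^2=C_\Lambda b_R^2$.
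* If $|x-y|<R/16$ and $\chi_i(x)\ne\chi_i(y)$, both points lie in $Z$, where $\rho\le C_\Lambda R^{-mp}b_R^p$. Since $\int|\chi_i(x+w)-\chi_i(x)|\,dx_1=|w_1|$, these pairs contribute at most
$$C_\Lambda R^{-2mp}b_R^{2p}\,R^{N-1}\int_{|w|<R}|w|^{-\beta}dw=C_\Lambda b_R^{2p}.$$

The support of $\partial_1\chi_i$ lies in $Z$. By (17) and $m(p+1)=N-1$,
$$0\le\int F(u)\,\partial_1\chi_i\le C_\Lambda\varepsilon^\alpha\sum_Rb_R^{p+1}\le C_\Lambda\varepsilon^\alpha .$$
This proves convergence, together with $T_i\le C_\Lambda\sum_Rb_R^2$.

The integrand of the double integral is nonnegative, and $\int_{B^j}\rho\ge c\,d_j^{m+1}$. If $\gamma_i=\bar\gamma_i$, the two adjacent cores therefore contribute at least a constant $2T_*>0$ depending only on $\Lambda$. By (20), choose $K$ so that $T_i<T_*$ whenever $\gamma_i=K\bar\gamma_i$. Finally take $\varepsilon$ small. ∎

### 5.5. A fixed point

Given the gaps and $u$, define $\mathsf e_i\in X$ by
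$$G*f(u)=A_i[V+\mathcal A\varphi_i+\mathsf e_i]_i\quad\text{on }B^i .$$
Taylor's formula, (18) and (19) give $\|\mathsf e_i\|\le C\theta^2$. Let $(\tilde\varphi_i,c_i)$ solve (14) with $e=\mathsf e_i$, and put
$$\tilde u=G*f(u)+\sum_iA_i\big[G*(W(\tilde\varphi_i-\varphi_i))+c_iY\big]_i .$$
With $\mathcal Q_i=1_B\big(f_0(V+\varphi_i)-f_0(V)-W\varphi_i\big)=O(\theta^2)$, we have
$$\tilde u-U=G*\mathcal R+\sum_iA_i\big[G*(\mathcal Q_i+W\tilde\varphi_i)+c_iY\big]_i .$$
So $|\tilde u-U|\le C\theta^2U\le\theta U$. Let $\tilde\gamma_i$ be the point of $[\bar\gamma_i,K\bar\gamma_i]$ nearest to $\gamma_i+T_i-T_*$.

We have defined a self-map $(\gamma,\,u/U-1)\mapsto(\tilde\gamma,\,\tilde u/U-1)$ of the closed convex set
$$\prod_i[\bar\gamma_i,K\bar\gamma_i]\times\{\psi\in C(\mathbb R^N):\ \psi=\psi(x_1,|x'|),\ |\psi|\le\theta\}.$$
We use the product topology on the gaps and locally uniform convergence on $\psi$.

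With the parameters fixed, all densities defining $U$ and $\tilde u$ are dominated by a fixed multiple of $H^{m+2s}$. This function is bounded and has finite potential. Hence the potentials depend continuously on the data and are equicontinuous on compact sets. Also, $U$ is locally bounded below. Each $T_i$ is continuous: its kernel is locally integrable, and the estimates in Lemma 7 make its tails uniformly small.

The map is thus continuous with relatively compact image. The Schauder–Tychonoff theorem gives a fixed point.

At this point $T_i=T_*$ for every $i$. Indeed, $T_i>T_*$ would force $\gamma_i=K\bar\gamma_i$, and $T_i<T_*$ would force $\gamma_i=\bar\gamma_i$. Both contradict Lemma 7.

On $B^i$, the identity $u=\tilde u$ reads
$$A_i[\varphi_i-\tilde\varphi_i]_i=\sum_{j\ne i}A_j\big[G*(W(\tilde\varphi_j-\varphi_j))\big]_j .$$
By (18), $\sup_i\|\varphi_i-\tilde\varphi_i\|\le C\theta^2\sup_i\|\varphi_i-\tilde\varphi_i\|$. So these differences vanish, and
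$$u=G*f(u)+\sum_ic_iA_i[Y]_i. \tag{21}$$
Since $u>0$ and $f$ is smooth on $(0,\infty)$, local regularity gives $u\in C^\infty$.

### 5.6. The multipliers vanish

For $\eta\in C_c^\infty$, symmetrization and integration by parts give
$$T[\eta]=\int\eta\,\rho\,\partial_1(u-G*\rho).$$
This is justified by first replacing $G$ with $(|x|^2+\delta^2)^{-\beta/2}$ and letting $\delta\to0$.

The identity extends to $\eta=\chi_{i-1}-\chi_i$. To see this, multiply $\eta$ by a cutoff in $x'$ at scale $L$. The term containing the increment of the cutoff is at most
$$\frac CL\int\eta\,\rho\,(G*\rho),$$
and this integral is finite by (16). The other terms converge by dominated convergence.

This $\eta$ equals $1$ on $B^i$ and $0$ on every other core. So (21) gives
$$0=T_{i-1}-T_i=c_iA_i\int\rho\,\partial_1[Y]_i .$$
By (19), the last integral is a positive multiple of
$$\int(\rho_0+O(\theta))\,\partial_1Y=-\int Y^2+O(\theta)\ne0 .$$
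Hence every $c_i$ vanishes, and $\mathcal Lu=f(u)$.

With all parameters now fixed, Lemma 6 gives
$$0<u\le CH^m\le Cd(|x|)^{-m}\le Ch(|x|),$$
and $u\to0$ because $d\to\infty$. By (16) and (17),
$$\int_{B_R}uf(u)\le C\int_{B_R}H^{N-1}\le CR .$$

Finally, for every $i$,
$$u(z_i)\ge\tfrac12A_iV(0)>3A_iV(R_0)\ge\max_{\partial B^i}u .$$
Given any $x_0$, choose a core $B^i$ not containing it. The sphere centred at $x_0$ through $z_i$ is connected and is not contained in $B^i$, so it meets $\partial B^i$. Thus $u$ is not constant on that sphere, and is not radial about $x_0$. ∎
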